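# Isophasal metrics on $\mathbb R^n$ for every $n\ge 4$, and isospectral metrics on $S^3$ and $S^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct non-isometric, non-trapping metrics on $\mathbb R^n$ that are Euclidean outside an arbitrarily small ball and have the same scattering phase and resonances. The lowest dimension previously known was six. The same construction gives isospectral, non-isometric metrics on every closed connected manifold of dimension at least three with an effective action of a two-torus, in particular on $S^3$ and $S^4$.

## 1. Introduction

Two compactly supported perturbations of the Euclidean metric $g_E$ on $\mathbb R^n$ are *isophasal* if they have the same scattering phase. The definitions are recalled in Section 4. All metrics are smooth, and $\Delta$ denotes the nonnegative Laplacian on functions.

### Previous results

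Gordon and Perry [GP] constructed continuous families of isophasal, non-isometric metrics on $\mathbb R^n$ for $n\ge8$, and pairs on $\mathbb R^6$. Their metrics are Euclidean outside a compact set of arbitrarily small volume.

These metrics come from the torus action method of Gordon [G] and Schueth [S]. The first isospectral metrics on spheres and balls are due to Gordon [G] and Szabó [Sz]. Schueth [S] lowered the dimensions to $S^5$ and $B^6$ for pairs, and to $S^7$ and $B^8$ for continuous families.

Sunada's method [Su] gives lower-dimensional examples, such as the isophasal surfaces of Brooks and Perry [BP], but these are not simply connected. See [GPS] for a survey. To my knowledge, no isophasal examples were known on $\mathbb R^n$ with $n\le5$, and no isospectral examples were known on $S^d$ with $d\le4$.

### New results

**Theorem A.** *Let $n\ge4$, $p=\lfloor n/2\rfloor-1$ and $0<\varepsilon<1$. There are $2^p$ metrics $g_\sigma$ on $\mathbb R^n$, indexed by $\sigma\in\{\pm1\}^p$, with the following properties.*

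1. *Each $g_\sigma$ equals $g_E$ on $\{|x|\ge\varepsilon\}$, satisfies $(1-\varepsilon)g_E\le g_\sigma\le(1+\varepsilon)g_E$, and has no trapped geodesics.*
2. *The $g_\sigma$ are pairwise non-isometric. The isometry group of each is $S^1$ for even $n$ and $S^1\times\mathbb Z_2$ for odd $n$.*
3. *Their scattering matrices are conjugate by unitary operators independent of the energy. They have the same scattering phase, and the same resonances with multiplicities.*
4. *Their restrictions to $\{|x|\le2\varepsilon\}$ are pairwise non-isometric, and are both Dirichlet and Neumann isospectral.*

In particular there are isophasal pairs on $\mathbb R^4$ and $\mathbb R^5$, and isophasal quadruples on $\mathbb R^6$ and $\mathbb R^7$.

**Theorem B.** *Every closed connected manifold of dimension $d\ge3$ with an effective smooth action of a two-torus carries a pair of isospectral, non-isometric metrics. This includes $S^d$ for all $d\ge3$, as well as $S^2\times S^2$ and $\mathbb{CP}^2$.*

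Theorem A improves the dimension in which isophasal metrics exist. Its isophasal sets are finite, so it does not lower the bound $n\ge8$ for continuous families. The cases of $\mathbb R^2$ and $\mathbb R^3$ are not settled here.

### The idea

The torus action method requires an isometric action of a torus of dimension at least two. By Theorem A(2), our metrics on $\mathbb R^n$ have no such action.

We still decompose functions into Fourier modes under a torus, as in [G, S], but we let the Laplacian couple neighbouring modes. It is classical that the phases of the off-diagonal entries of a Hermitian tridiagonal matrix can be changed at will by a diagonal unitary conjugation. We construct metrics whose Laplacians differ only in such phases. The passage from an intertwining operator to the scattering phase follows [GP].

## 2. The intertwining construction

### 2.1. Fourier multipliers

Let $p\ge1$, and let $T=(\mathbb R/2\pi\mathbb Z)^{p+1}$ act smoothly on a manifold $M$, with generating vector fields $X_0,\dots,X_p$. Write $e_0,\dots,e_p$ for the standard basis of $\mathbb Z^{p+1}$.

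A function $u$ has *weight* $k\in\mathbb Z^{p+1}$ if $X_ju=ik_ju$ for all $j$. The projection onto weight $k$ is
$$\Pi_ku(x)=\int_Te^{-ik\cdot\alpha}\,u(\alpha\cdot x)\,d\alpha ,$$
where $d\alpha$ is normalized Haar measure. A *unimodular multiplier* is an operator
$$U=\sum_k w(k)\Pi_k,\qquad |w(k)|=1 .$$
It is unitary on $L^2(M,\mu)$ for every smooth invariant measure $\mu$, and its inverse is again a unimodular multiplier.

For smooth $u$ and every $N$,
$$(1+|k|^2)^N\,\Pi_ku=\Pi_k\Big(1-\sum_jX_j^2\Big)^Nu .$$
Hence the series for $Uu$ converges locally uniformly with all derivatives. It follows that $U$ preserves $C^\infty(M)$ and $C_c^\infty(M)$. It also commutes with $T$-invariant differential operators, and with restriction to invariant submanifolds.

### 2.2. The metrics

Fix a $T$-invariant metric $\gamma$ on $M$, and put $a=|X_0|_\gamma$. Let $F_1,\dots,F_p\in C_c^\infty(M;\mathbb C)$ have pairwise disjoint supports, with $F_j$ of weight $e_j$. Assume that
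$$\gamma(X_0,X_j)=0\quad\text{and}\quad |X_j|_\gamma=a>0\qquad\text{on }\operatorname{supp}F_j. \tag{1}$$

For $\sigma\in\{\pm1\}^p$, put $V_j=X_j+i\sigma_jX_0$. Define $g_\sigma$ through its dual metric:
$$g_\sigma^{-1}=\gamma^{-1}+\sum_{j=1}^p a^{-2}\Big[\big(\sqrt{1+|F_j|^2}-1\big)(X_j\otimes X_j+X_0\otimes X_0)+\operatorname{Re}\big(F_j\,V_j\otimes V_j\big)\Big]. \tag{2}$$
The $j$th summand is understood to be zero outside $\operatorname{supp}F_j$, and it is smooth. Write $\Delta_\sigma$ for the Laplacian of $g_\sigma$, and put $\mathbf 1=(1,\dots,1)$.

**Proposition 1.** *Each $g_\sigma$ is a Riemannian metric with the same volume measure $\mu$ as $\gamma$. There is a unimodular multiplier $U_\sigma$ such that*
$$U_\sigma\Delta_{\mathbf 1}=\Delta_\sigma U_\sigma\qquad\text{on }C^\infty(M).$$

*Proof.* At a point of $\operatorname{supp}F_j$, extend $X_j/a,\ X_0/a$ to a $\gamma$-orthonormal basis. In this basis, $g_\sigma^{-1}$ is the direct sum of an identity matrix and
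$$\begin{pmatrix}\sqrt{1+|F_j|^2}+\operatorname{Re}F_j&-\sigma_j\operatorname{Im}F_j\\[2pt]-\sigma_j\operatorname{Im}F_j&\sqrt{1+|F_j|^2}-\operatorname{Re}F_j\end{pmatrix}.$$
The eigenvalues $\sqrt{1+|F_j|^2}\pm|F_j|$ of this block are positive and have product $1$. This proves the first assertion.

Consequently $\Delta_\sigma u=-\operatorname{div}_\mu(g_\sigma^{-1}du)$. The fields $X_j$ preserve $\mu$, and the functions $a$ and $|F_j|^2$ are invariant. Therefore
$$\Delta_\sigma u=Lu-\frac12\sum_{j=1}^pa^{-2}\Big[V_j(F_jV_ju)+\overline V_j(\overline F_j\overline V_ju)\Big],$$
where $L$ is a $T$-invariant differential operator independent of $\sigma$.

For integers $l,m$, put
$$c_\pm(l,m)=(l\pm im)(l+1\pm im),$$
so that $c_-=\overline{c_+}$. Suppose $u$ has weight $k$. Then
$$V_ju=i(k_j+i\sigma_jk_0)u,\qquad \overline V_ju=i(k_j-i\sigma_jk_0)u .$$
The functions $F_ju$ and $\overline F_ju$ have weights $k+e_j$ and $k-e_j$. Thus
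$$\Delta_\sigma u=Lu+\frac12\sum_{j=1}^pa^{-2}\Big[c_{\sigma_j}(k_j,k_0)\,F_ju+\overline{c_{\sigma_j}(k_j-1,k_0)}\;\overline F_ju\Big]. \tag{3}$$

We now define numbers $w(l,m)$ of modulus one satisfying
$$w(l+1,m)\,c_+(l,m)=w(l,m)\,c_-(l,m)\qquad(l,m\in\mathbb Z). \tag{4}$$
For $m=0$ we have $c_+=c_-$, and we take $w(l,0)=1$. For $m\ne0$ we have $|c_+|=|c_-|\ne0$. We then set $w(0,m)=1$ and solve (4) recursively in both directions.

Put
$$w_\sigma(k)=\prod_{j:\,\sigma_j=-1}w(k_j,k_0),\qquad U_\sigma=\sum_kw_\sigma(k)\Pi_k .$$
For every $k$ and every $j\ge1$, equation (4) gives
$$w_\sigma(k+e_j)\,c_+(k_j,k_0)=w_\sigma(k)\,c_{\sigma_j}(k_j,k_0). \tag{5}$$
In (5), replace $k$ by $k-e_j$, take complex conjugates, and multiply by $w_\sigma(k)w_\sigma(k-e_j)$. The result is
$$w_\sigma(k-e_j)\,\overline{c_+(k_j-1,k_0)}=w_\sigma(k)\,\overline{c_{\sigma_j}(k_j-1,k_0)}. \tag{6}$$

If $u$ has weight $k$, so does $Lu$. Equations (3), (5) and (6) therefore give
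$$U_\sigma\Delta_{\mathbf 1}u=w_\sigma(k)\Delta_\sigma u=\Delta_\sigma U_\sigma u .$$
The identity for all smooth $u$ follows by summing the Fourier series, which converges in $C^\infty$. ∎

If the metrics are complete, their Laplacians are essentially self-adjoint on $C_c^\infty(M)$. Since $U_\sigma$ maps this space onto itself,
$$\Delta_\sigma=U_\sigma\Delta_{\mathbf 1}U_\sigma^{-1}\quad\text{as self-adjoint operators on }L^2(M,\mu). \tag{7}$$

### 2.3. Distinguishing the signs

Both non-isometry proofs will reduce to the following lemma.

**Lemma 2.** *Suppose the supports of the $F_j$ lie in an invariant open set $B\times T$, with coordinates $(b,\theta)$ in which $X_j=\partial_{\theta_j}$. Suppose also that:*

- *$\gamma=\gamma_B+a(b)^2\sum_{i=0}^pd\theta_i^2$ on these supports, where $\gamma_B$ is a metric on $B$;*
- *$F_j=f_j(b)e^{i\theta_j}$, where each $f_j$ takes both a nonzero real value and a nonzero purely imaginary value.*

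*Let $A(b,\theta)=(b,\kappa\theta+\alpha)$, with $\kappa\in\{\pm1\}$ and $\alpha\in T$. If $A^*g_\tau=g_\sigma$ on $B\times T$, then*
$$\sigma=\tau,\qquad\kappa=1,\qquad\alpha_1=\dots=\alpha_p=0 .$$

*Proof.* Fix $j\ge1$ and let $\zeta=d\theta_j-i\,d\theta_0$. Then $\zeta(V_j)=1+\sigma_j$ and $\zeta(\overline V_j)=1-\sigma_j$. Extend the dual metrics complex bilinearly. On $\operatorname{supp}F_j$, both $\gamma^{-1}$ and $X_j\otimes X_j+X_0\otimes X_0$ vanish on $(\zeta,\zeta)$. So on that set, (2) gives
$$\frac{a^2}{2}\,g_\sigma^{-1}(\zeta,\zeta)=\begin{cases}F_j,&\sigma_j=1,\\ \overline F_j,&\sigma_j=-1.\end{cases}$$
The map $A$ preserves $a$, $\zeta\otimes\zeta$ and $\operatorname{supp}F_j$.

If $\sigma_j\ne\tau_j$, it follows that $F_j\circ A=\overline F_j$, that is,
$$f_j(b)\,e^{i\alpha_j}e^{i\kappa\theta_j}=\overline{f_j(b)}\,e^{-i\theta_j}\qquad\text{for all }b,\theta_j .$$
Hence $\kappa=-1$ and $e^{i\alpha_j}f_j=\overline f_j$. A nonzero real value of $f_j$ gives $e^{i\alpha_j}=1$, and a nonzero imaginary value gives $e^{i\alpha_j}=-1$. This is a contradiction.

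Thus $\sigma_j=\tau_j$, and then $F_j\circ A=F_j$. This forces $\kappa=1$ and $\alpha_j=0$. ∎

## 3. The metrics on $\mathbb R^n$

### 3.1. Construction

Write a point of $\mathbb R^n$ as $(z_0,\dots,z_p,t)$, with $z_j\in\mathbb C$ and $t\in\mathbb R$. When $n$ is even, the coordinate $t$ is absent and all references to it should be ignored. The torus $T$ acts by rotating the $z_j$.

Let $\Sigma=S^{n-1}$, with round metric $h_\circ$. On $\Sigma$, write $z_j=\rho_je^{i\theta_j}$. The part of $\Sigma$ where all $z_j\ne0$ is $Q\times T$, where
$$Q=\Big\{(\rho_0,\dots,\rho_p,t):\ \rho_j>0,\ \sum\rho_j^2+t^2=1\Big\}.$$
There we have $h_\circ=h_Q+\sum\rho_j^2\,d\theta_j^2$, with $h_Q$ the round metric of $Q$. Put $\rho_*=(p+1)^{-1/2}$. Let $Q'\subset Q$ be a small neighbourhood of $(\rho_*,\dots,\rho_*,0)$, symmetric under $t\mapsto-t$.

Choose the following smooth functions:

- $\phi:\mathbb R\to[0,\infty)$, positive exactly on $(-1,0)$;
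- $\beta\in C_c^\infty((-2,-1))$, nonnegative and not identically zero;
- $\chi\in C_c^\infty((-3,-2)\times Q')$, with values in $[0,1]$, even in $t$, and such that the interior $O$ of $\{\chi=1\}$ is nonempty;
- $f_1,\dots,f_p\in C_c^\infty(O;\mathbb C)$, even in $t$, with pairwise disjoint supports, each taking a nonzero real value and a nonzero purely imaginary value.

Let $Z=\sum_{j=0}^p(j+1)X_j$. Define a smooth family $h(s)$, $s\in\mathbb R$, of $T$-invariant metrics on $\Sigma$ by
$$\begin{aligned}
h(s)&=e^{2\phi(s)}h_\circ, &&-1<s<0,\\
h(s)^{-1}&=h_\circ^{-1}+\beta(s)\,Z\otimes Z, &&-2<s<-1,\\
h(s)&=h_Q+\sum_{j=0}^p\big((1-\chi)\rho_j+\chi\rho_*\big)^2d\theta_j^2, &&-3<s<-2,
\end{aligned}$$
and $h(s)=h_\circ$ for all other $s$. The third expression equals $h_\circ$ off the support of $\chi$, so it extends smoothly to all of $\Sigma$.

For $\delta>0$, put
$$r=|x|,\qquad s=\delta\log(r/\varepsilon),\qquad\gamma=dr^2+r^2h(s).$$
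This metric is Euclidean for $r\ge\varepsilon$ and near the origin. We call the regions corresponding to the three intervals above the *outer*, *middle* and *inner shells*.

Set $F_j=f_j(s,\rho,t)\,e^{i\theta_j}$. On the supports of these functions,
$$\gamma=dr^2+r^2h_Q+r^2\rho_*^2\sum_{i=0}^p d\theta_i^2 .$$
So (1) and the hypotheses of Lemma 2 hold, with $B=(0,\infty)\times Q$ and with $a=r\rho_*$ on these supports.

Define $g_\sigma$ by (2). The added terms are tangent to the spheres and carry the factor $r^{-2}$. Hence
$$g_\sigma=dr^2+r^2h_\sigma(s), \tag{8}$$
where $h_\sigma(s)$ is a smooth family of metrics on $\Sigma$. This family does not depend on $\delta$, and it equals $h(s)$ for $s\notin(-3,-2)$. By (8), every ray $r\mapsto r\omega$, $\omega\in\Sigma$, is a unit-speed geodesic of every $g_\sigma$.

### 3.2. Proof of Theorem A(1)

Take $Q'$ small, and take $\phi$, $\beta$ and the $f_j$ small in the supremum norm. Then
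$$(1-\varepsilon)h_\circ\le h_\sigma(s)\le(1+\varepsilon)h_\circ$$
for all $s$ and $\sigma$. This gives the required bounds on $g_\sigma$.

Next choose $\delta$ so small that $\delta\,\partial_sh_\sigma\ge-h_\sigma$ for all $s$ and $\sigma$. From (8),
$$\operatorname{Hess}_{g_\sigma}\frac{r^2}{2}=dr^2+\frac r2\,\partial_r(r^2h_\sigma)=dr^2+r^2\Big(h_\sigma+\frac\delta2\,\partial_sh_\sigma\Big)\ge\frac12\,g_\sigma .$$
The inequality also holds at the origin, where the metric is Euclidean. Along any unit-speed geodesic, the second derivative of $r^2$ is therefore at least $1$. So every geodesic escapes to infinity in both directions. ∎

### 3.3. Proof of Theorem A(2)

Let $\Phi:(\mathbb R^n,g_\sigma)\to(\mathbb R^n,g_\tau)$ be an isometry.

*Step 1: $\Phi$ is an orthogonal map on $E=\{r>\varepsilon\}$.* On the outer shell, both metrics equal $dr^2+W(r)^2h_\circ$, where $W=re^{\phi(s)}$. Planes tangent to the spheres have sectional curvature $(1-W'^2)/W^2$.

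This curvature cannot vanish identically on an interval $(\varepsilon',\varepsilon)$. If it did, the conditions $W(\varepsilon)=\varepsilon$ and $W'(\varepsilon)=1$ would give $W=r$ there, contradicting $\phi>0$.

So for both metrics, the support of the curvature tensor contains the sphere $\{r=\varepsilon\}$ and lies in $\{r\le\varepsilon\}$. Thus $E$ is the unique component of the complement of this support with noncompact closure. It follows that $\Phi(E)=E$.

A Euclidean local isometry on a connected open set is the restriction of a rigid motion. So $\Phi|_E$ is the restriction of a rigid motion $A$. Since $A(E)=E$, we have $A\in O(n)$.

*Step 2: $\Phi=A$ everywhere.* For $\omega\in\Sigma$, the curves $r\mapsto\Phi(r\omega)$ and $r\mapsto rA\omega$ are $g_\tau$-geodesics. They agree on an open interval, so they agree for all $r\ge0$.

*Step 3: the form of $A$.* On the middle shell, both metrics equal $\gamma$. Since $A$ preserves $r$ and $h_\circ$, and $\beta\not\equiv0$, it preserves $Z\otimes Z$. Now $Z(x)=Jx$ for the linear map
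$$J(z_0,\dots,z_p,t)=\big(iz_0,\,2iz_1,\,\dots,\,(p+1)iz_p,\,0\big).$$
Thus $AJx=\pm JAx$ for each $x$. A real vector space is not the union of two proper subspaces, so $AJ=\kappa JA$ for a single sign $\kappa$.

In particular $A$ commutes with $J^2$. It therefore preserves each coordinate plane $\mathbb C$ and the $t$-axis. On all of these planes it is complex linear if $\kappa=1$, and conjugate linear if $\kappa=-1$.

The reflection $t\mapsto-t$ is an isometry of all our metrics. After composing with it if necessary, we have
$$A(b,\theta)=(b,\kappa\theta+\alpha)\quad\text{on }B\times T .$$

Lemma 2 now shows that $\sigma=\tau$ and that $A$ is a rotation of $z_0$ alone. Conversely, these rotations preserve $\gamma$ and all $F_j$ and $X_j$, so they are isometries of $g_\sigma$. This proves non-isometry and determines the isometry groups. ∎

### 3.4. Proof of Theorem A(4)

The multiplier $U_\sigma$ acts bijectively on smooth functions on the closed ball $\{r\le2\varepsilon\}$, and it intertwines the Laplacians. It commutes with restriction to the boundary, and with $\partial_r$ near the boundary. So it identifies the Dirichlet eigenspaces, and also the Neumann eigenspaces.

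An isometry between two of these balls preserves the distance to the boundary, which is $2\varepsilon-r$ by (8). It therefore preserves the connected Euclidean collar $\{\varepsilon<r<2\varepsilon\}$, and it agrees there with an element of $O(n)$. Steps 2 and 3 above then give $\sigma=\tau$. ∎

## 4. Scattering: proof of Theorem A(3)

We use the following standard facts about a compactly supported perturbation $g$ of $g_E$; see [M] and [GP, §2].

For $\lambda>0$ and $\varphi\in C^\infty(\Sigma)$, there is a unique smooth solution of $(\Delta_g-\lambda^2)u=0$ with an expansion
$$u(r\omega)=r^{(1-n)/2}\big(e^{-i\lambda r}\varphi(\omega)+e^{i\lambda r}\varphi_+(\omega)\big)+O(r^{-(n+1)/2}),\qquad r\to\infty, \tag{9}$$
where $\varphi_+\in C^\infty(\Sigma)$. The *scattering matrix* is defined by $S(\lambda)\varphi=\varphi_+$.

The Euclidean scattering matrix $S_E(\lambda)$ is a constant multiple of pullback by the antipodal map. The operator $S(\lambda)S_E(\lambda)^{-1}$ is unitary on $L^2(\Sigma)$ and differs from the identity by a trace class operator. The *scattering phase* is
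$$\frac1{2\pi i}\log\det\big(S(\lambda)S_E(\lambda)^{-1}\big).$$

The resolvent $R(\lambda)=(\Delta_g-\lambda^2)^{-1}$, $\operatorname{Im}\lambda>0$, continues meromorphically as a map $L^2_{\rm comp}\to L^2_{\rm loc}$. The continuation is to $\mathbb C$ for odd $n$, and to the logarithmic cover of $\mathbb C\setminus\{0\}$ for even $n$. Its poles are the *resonances*.

**Scattering matrices.** Write $S_\sigma$ for the scattering matrix of $g_\sigma$. Put $U=U_\sigma$, and let $U_\Sigma$ be the multiplier on $\Sigma$ with the same coefficients $w_\sigma(k)$. It is unitary on $L^2(\Sigma)$, and
$$(Uu)(r\,\cdot)=U_\Sigma\big(u(r\,\cdot)\big).$$

Let $u$ be the solution (9) for $g_{\mathbf 1}$ with incoming data $\varphi$. Let $\tilde u$ be the solution for $g_\sigma$ with incoming data $U_\Sigma\varphi$. By Proposition 1, $v=Uu-\tilde u$ is a smooth solution of $(\Delta_\sigma-\lambda^2)v=0$. In the norm of $L^2(\Sigma)$,
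$$v(r\,\cdot)=r^{(1-n)/2}e^{i\lambda r}\psi+O(r^{-(n+1)/2}),\qquad \psi=U_\Sigma S_{\mathbf 1}(\lambda)\varphi-S_\sigma(\lambda)U_\Sigma\varphi . \tag{10}$$

We show that $\psi=0$. Expand $v(r\,\cdot)$ and $\psi$ in an orthonormal basis of spherical harmonics, with coefficients $v_\nu(r)$ and $\psi_\nu$. For $r>\varepsilon$, each $v_\nu$ solves the radial Helmholtz equation. It is therefore $r^{1-n/2}$ times a linear combination of the two Hankel functions of $\lambda r$ of the appropriate order.

By (10), only the outgoing Hankel function occurs. The Wronskian $r^{n-1}\operatorname{Im}(\overline{v_\nu}\,v_\nu')$ is constant, and letting $r\to\infty$ shows that it equals $\lambda|\psi_\nu|^2$. Green's formula for $g_\sigma$ on a ball of radius $r>\varepsilon$, together with Parseval's identity, gives
$$0=\operatorname{Im}\int_{|x|=r}\overline v\,\partial_rv=\lambda\sum_\nu|\psi_\nu|^2 .$$
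Thus $\psi=0$, and
$$S_\sigma(\lambda)=U_\Sigma\,S_{\mathbf 1}(\lambda)\,U_\Sigma^{-1}\qquad\text{for all }\lambda>0 .$$

**Scattering phase.** The antipodal map commutes with $T$, so $S_E(\lambda)$ commutes with $U_\Sigma$. Hence $S_\sigma S_E^{-1}$ and $S_{\mathbf 1}S_E^{-1}$ are unitarily conjugate. Their determinants agree for all $\lambda>0$, so the scattering phases agree.

**Resonances.** By (7), the resolvents satisfy $R_\sigma(\lambda)=UR_{\mathbf 1}(\lambda)U^{-1}$ for $\operatorname{Im}\lambda>0$. Since $U$ commutes with radial cutoff functions, it is an isomorphism of $L^2_{\rm comp}$ and of $L^2_{\rm loc}$. The identity therefore persists under meromorphic continuation. So the poles coincide and all Laurent coefficients are conjugate by $U$. In particular, the multiplicities coincide.

This completes the proof of Theorem A. ∎

**Remark.** In the new dimensions $n=4,5$, the common set of resonances is infinite. By results of Sá Barreto–Tang [ST] and Tang [T], as stated in [GP, §§1, 5], this holds whenever
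$$\int\big(5\,\mathrm{Scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\big)\,d\mu\ne0 .$$
In terms of the Weyl tensor and the trace-free Ricci tensor $\mathrm{Ric}_0$, the integrand is
$$2|\mathrm{Weyl}|^2+\Big(\frac8{n-2}-2\Big)|\mathrm{Ric}_0|^2+\Big(5-\frac2n+\frac4{n(n-1)}\Big)\mathrm{Scal}^2 .$$
All three coefficients are positive for $n=4,5$, and our metrics are not flat.

## 5. Closed manifolds: proof of Theorem B

Here $p=1$, and we write $g_\pm$ for the two metrics. We choose the background metric so that one torus orbit is singled out by its scalar curvature and has few symmetries.

An effective torus action on a connected manifold has a free orbit, by the principal orbit theorem. By the slice theorem, this orbit has an invariant neighbourhood
$$\{y\in\mathbb R^m:|y|<5\}\times T,\qquad m=d-2\ge1,$$
on which $T$ acts by translation in the second factor.

**Step 1: a flat torus with few symmetries.** Let
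$$G_0=3\,d\theta_0^2+2\,d\theta_0\,d\theta_1+4\,d\theta_1^2 .$$
On $\mathbb Z^2$, the associated quadratic form is $2k^2+3l^2+(k+l)^2$. It takes the value $3$ only at $\pm(1,0)$, and the value $4$ only at $\pm(0,1)$. These two vectors are not orthogonal, so the only lattice automorphisms preserving the form are $\pm I$. Hence every isometry of $(T,G_0)$ has the form $\theta\mapsto\kappa\theta+\alpha$, with $\kappa=\pm1$.

Choose a smooth family $G(s)$ of invariant metrics on $T$, equal to $G_0$ for $s\le1$ and to $d\theta_0^2+d\theta_1^2$ for $s\ge2$. Using an invariant cutoff function, choose an invariant metric $\gamma_0$ on $M$ that equals $|dy|^2+G(|y|)$ on
$$\mathcal N=\{|y|<4\}\times T .$$

**Step 2: marking one orbit.** Choose a smooth real radial function $P$ on $\mathbb R^m$, compactly supported in $\{|y|<1\}$ and with integral zero. Require that it attain its positive maximum only at $0$, with negative definite Hessian there.

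There is a smooth radial function $\psi$, compactly supported in $\{|y|<1\}$, with $\Delta_y\psi=P$. Indeed, writing radial functions in terms of $s=|y|$, take
$$\psi'(s)=-s\int_0^1P(st)\,t^{m-1}\,dt,\qquad\psi(1)=0 .$$
The right side is smooth and odd in $s$. It vanishes beyond the support of $P$, because $P$ has integral zero.

For small $\eta>0$, put $v(y)=1+\eta\,\psi(y/\eta)$. Let $\gamma$ be the invariant metric equal to $|dy|^2+v^{4/3}G_0$ on $\{|y|<1\}\times T$, and to $\gamma_0$ elsewhere.

A warped product $|dy|^2+W^2G_0$ with flat two-dimensional fibre has scalar curvature $4\Delta_yW/W-2|\nabla W|^2/W^2$. Taking $W=v^{2/3}$ gives, on $\{|y|<1\}\times T$,
$$\mathrm{Scal}_\gamma=\frac83\,\frac{\Delta_yv}{v}=\frac8{3\eta}\Big(\frac{P}{1+\eta\psi}\Big)(y/\eta). \tag{11}$$
The function $P/(1+\eta\psi)$ has a critical point at $0$, and it tends to $P$ in $C^2$ as $\eta\to0$. So for small $\eta$, it attains its maximum only at $0$. The maximum of (11) tends to infinity as $\eta\to0$.

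**Step 3: the isospectral pair.** Choose $f\in C_c^\infty((2,3);\mathbb C)$ taking the values $1$ and $i$, and set
$$F_1=f(|y|)\,e^{i\theta_1}.$$
Condition (1) holds, with $a=1$ on $\operatorname{supp}F_1$. Define $g_\pm$ by (2). By (7), these metrics are isospectral.

Both metrics equal $\gamma$ on $\{|y|<1\}\times T$, and outside that set they do not depend on $\eta$. We can therefore fix $\eta$ so small that the scalar curvature of each attains its global maximum exactly on
$$T_0=\{0\}\times T .$$

**Step 4: non-isometry.** Suppose $\Phi:(M,g_+)\to(M,g_-)$ is an isometry. Then $\Phi(T_0)=T_0$. Both metrics induce the same constant multiple of $G_0$ on $T_0$. By Step 1,
$$\Phi(0,\theta)=(0,\kappa\theta+\alpha).$$

On $\mathcal N$, the metrics have the form
$$g_\pm=|dy|^2+\sum_{i,j=0}^1G^\pm_{ij}(|y|,\theta)\,d\theta_i\,d\theta_j . \tag{12}$$
Hence the curves $s\mapsto(sy,\theta)$ are the geodesics normal to $T_0$, for both metrics. Since $\Phi$ commutes with the normal exponential maps,
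$$\Phi(y,\theta)=\big(C(\theta)y,\ \kappa\theta+\alpha\big)\quad\text{on }\mathcal N,$$
for a smooth map $C:T\to O(m)$.

By (12), the $y$-directions are orthogonal to the $\theta$-directions in both metrics. Since $\Phi$ is an isometry,
$$\big\langle C(\theta)\xi,\ (\partial_{\theta_j}C)(\theta)\,y\big\rangle=0\qquad\text{for all }\xi\in\mathbb R^m,\ |y|<4,\ j=0,1 .$$
Thus $C$ is constant.

Again by (12), the map $(y,\theta)\mapsto(C^{-1}y,\theta)$ is an isometry of $(\mathcal N,g_-)$. Composing it with $\Phi$, we find that $(y,\theta)\mapsto(y,\kappa\theta+\alpha)$ is an isometry from $(\mathcal N,g_+)$ to $(\mathcal N,g_-)$. This contradicts Lemma 2.

Finally, the two-torus acts effectively on $S^d\subset\mathbb C^2\times\mathbb R^{d-3}$ for $d\ge3$, and in the standard ways on $S^2\times S^2$ and $\mathbb{CP}^2$. ∎
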